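\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\so}{\mathscr O}
\newcommand{\sB}{\mathscr B}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sT}{\mathscr T}
\newcommand{\bT}{\overline{\mathscr T}}
\newcommand{\uC}{\underline C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\eet}{\textup{\'et}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Higgs}{Higgs}
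\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[The $p$-adic Simpson correspondence for open varieties]{On the $p$-adic Simpson correspondence for open varieties and Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the $p$-adic Simpson correspondence to all smooth algebraic varieties, proper or not: $v$-vector bundles with algebraic spectral variety are equivalent, as an exact tensor category, to Higgs bundles whose spectral variety is algebraic and Lagrangian. The Higgs fields may have poles of any order at infinity. On a smooth Stein space we construct an equivalence over every Lagrangian spectral variety. Ertl, Gilles and Nizio{\l} suggested a correspondence with closed Higgs bundles on affine varieties. We obtain it in every rank when the spectral cover has algebraic branch locus, and we show that it fails in general, already in rank two on the affine plane.
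\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$, and let $C$ be its completed algebraic closure. We fix a generator of $\Z_p(1)$ and omit Tate twists.

Every $v$-vector bundle $V$ on a smooth rigid space $X$ over $C$ has a canonical Higgs field $\theta_V\colon V\to V\otimes\Omega^1_X$, by \cite{RC22} and \cite{Heu25}. For line bundles this is Heuer's Hodge--Tate logarithm. One would like to know which fields occur, and whether $V$ is described by an analytic Higgs bundle on $X$. There are two main results.

\begin{theorem}\label{known}
Let $X$ be a smooth rigid space over $C$.
\begin{enumerate}
\item {\rm(Faltings \cite{Fal05} for curves, Heuer \cite[Th.\,1.1]{Heu25})} If $X$ is proper, $v$-vector bundles and Higgs bundles on $X$ form equivalent exact tensor categories.
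\item {\rm(Ertl--Gilles--Nizio{\l} \cite[Th.\,1.4]{EGN24})} If $X$ is Stein, every closed $1$-form is the Hodge--Tate logarithm of a $v$-torsor under the sheaf of principal units.
\end{enumerate}
\end{theorem}

Part (1) cannot hold as stated for open varieties: on affine space, only closed forms come from $v$-line bundles \cite[Th.\,6.1]{Heu22}. Ertl, Gilles and Nizio{\l} proved the same for torsors under principal units on any smooth affine variety. They suggested that such varieties might have a Simpson correspondence involving ``closed'' Higgs bundles. In higher rank, the results available without properness either assume that the Higgs field is small or nilpotent \cite{Fal05,AGT16,LZ17,Wan23}, or twist the Higgs side by the gerbe of Bhatt and Zhang (see \cite{Bha26}). Shao \cite{Sha26} discusses the difficulties of the open case.

In this paper we construct the correspondence in all ranks and determine its limits. The joint eigenvalues of a Higgs field form a closed subspace $Z\subset T^*X$, finite over $X$, called the \emph{spectral variety}. The correct meaning of ``closed'' turns out to be that $Z$ is \emph{Lagrangian}: the tautological $1$-form $\lambda$ of $T^*X$ is closed on the smooth locus of $Z$. If $X$ is an algebraic variety, we call $Z$ \emph{algebraic} if it is an algebraic subvariety of $T^*X$. This puts no bound on the poles of the eigenvalues at infinity.

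\begin{theorem}\label{main}
Fix a ring-theoretic section $s$ of $\mathbf B^+_{\dR}/t^2\to C$ and a continuous homomorphism $\Exp\colon C\to1+\mathfrak m_C$ splitting the logarithm. For every smooth connected algebraic variety $X$ over $C$ there is an exact tensor equivalence
\[
\mathrm S_X\colon
\left\{\begin{array}{c}\text{Higgs bundles on $X^{\an}$ with algebraic}\\ \text{Lagrangian spectral variety}\end{array}\right\}
\xrightarrow{\ \sim\ }
\left\{\begin{array}{c}\text{$v$-vector bundles on $X^{\an}$ with}\\ \text{algebraic spectral variety}\end{array}\right\}.
\]
It preserves ranks and spectral varieties, and commutes with pullback along all morphisms of smooth varieties.
\end{theorem}

For proper $X$ the conditions on both sides are automatic, and we recover Theorem \ref{known}(1) for algebraic varieties. For any $X$, the right side contains the $v$-vector bundles attached to continuous $C$-linear representations of $\pi_1^{\eet}(X)$ (Proposition \ref{reps}).

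On Stein spaces we can allow transcendental spectral varieties. Write $\Higgs_Z(X)$ and $\Vect_Z(X_v)$ for the categories of Higgs bundles and of $v$-vector bundles whose spectral variety is contained in $Z$.

\begin{theorem}\label{stein}
Let $X$ be a smooth connected Stein space over $C$ and let $Z\subset T^*X$ be a Lagrangian spectral variety, with arbitrary singularities. There is an exact equivalence
\[\Higgs_Z(X)\simeq\Vect_Z(X_v)\]
preserving ranks and spectral varieties.
\end{theorem}

On a Stein curve every spectral variety is Lagrangian, so this classifies all $v$-vector bundles. In higher dimension it remains to ask whether non-Lagrangian spectral varieties occur.

\begin{theorem}\label{lagr}
\leavevmode
\begin{enumerate}
\item Let $X$ be a smooth connected variety and $V$ a $v$-vector bundle on $X^{\an}$. If the spectral variety of $V$ is \'etale over a dense algebraic open subset of $X$, then it is Lagrangian.
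\item On $\A^2_C$, and on every smooth connected Stein space of dimension at least $2$, there is a $v$-vector bundle of rank $2$ whose spectral variety is not Lagrangian.
\end{enumerate}
\end{theorem}

The hypothesis in (1) holds for all line bundles and for all algebraic spectral varieties. On an affine variety, Theorems \ref{stein} and \ref{lagr}(1) therefore classify the $v$-vector bundles whose spectral cover has algebraic branch locus. Part (2) shows that the suggested correspondence cannot extend to all $v$-vector bundles, and that the word ``algebraic'' cannot be removed from Theorem \ref{main}. We do not claim that the equivalences of Theorem \ref{stein} can be chosen compatibly for all $Z$, and we do not compare higher cohomology groups.

\vskip.2cm

We obtain the equivalences by twisting along the spectral variety, as in \cite{Heu25}. The twist requires a lift of a certain $\so$-torsor on $Z$ to the principal units, which we call an \emph{exponential}. Such lifts split a version of the Bhatt--Zhang gerbe; see also \cite[\S3]{Heu25}. Section \ref{prelim} recasts these known ideas in the form we need. The new work lies in deciding when exponentials exist.

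For Theorem \ref{main}, we attach to each closed algebraic $1$-form a canonical primitive modulo constants on the $v$-site. Modulo constants, the relevant torsor extends across the poles of the form to a compactification, where the primitive comparison theorem gives it a unique section. For Theorem \ref{stein}, we replace $\lambda$ by a closed form on a smooth Stein neighbourhood and apply Theorem \ref{known}(2). Showing that this replacement does not change the torsor on the singular space $Z$ takes a deformation argument.

Theorem \ref{lagr}(1) follows from a Liouville argument. It is reminiscent of the theorem, conjectured by Kontsevich and proved by Bitoun \cite{Bit19}, that $p$-supports of holonomic $D$-modules are Lagrangian. The example in Theorem \ref{lagr}(2) is built on a non-archimedean version of the classical Fatou--Bieberbach domains (see \cite{RR88}).

\subsubsection*{Notation and conventions}
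Varieties are separated $C$-schemes of finite type, and we often use the same letter for a variety and its analytification. Rigid spaces are separated and countable at infinity. Stein spaces are meant in the sense of Kiehl: increasing unions of affinoids, each a relatively compact Weierstrass domain in the next. We use resolution of singularities as in \cite{Tem18}, and the fact that proper surjections are $v$-covers.

We write $\nu\colon X_v\to X_{\eet}$ for the projection, $\so$ for the structure sheaf of $X_v$, $U=1+\mathfrak m_C\so^+$ for the principal units, and $\uC\subset\so$ for the sheaf of continuous $C$-valued functions. Put $B_2=\mathbf B^+_{\dR}/t^2$ and $\BB_2=\BB^+_{\dR}/t^2$. We use the standard exact sequences of $v$-sheaves
\begin{gather}
0\to\mu_{p^\infty}\to U\xrightarrow{\log}\so\to0,\label{logseq}\\
0\to\so\xrightarrow{t}\BB_2\to\so\to0,\label{bock}\\
0\to\Q_pt\to\BB^{\varphi=p}\to\so\to0,\label{fund}
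\end{gather}
and the natural map from \eqref{fund} to \eqref{bock}. For smooth $X$ there are functorial multiplicative isomorphisms $\HT\colon R^i\nu_*\so\simeq\Omega^i_X$, which send the Kummer class of a unit $x$ to $d\log x$ (see \cite{Sch13}, \cite[\S2]{EGN24}). If $X$ is affinoid or Stein, they give $H^i_v(X,\so)\simeq\Omega^i(X)$. The maps $s$ and $\Exp$ are fixed throughout. They exist because $C$ is formally smooth over $\Q$ and $\mu_{p^\infty}$ is divisible.

\section{Preliminaries}\label{prelim}

In this section $X$ is a smooth connected rigid space of dimension $d\ge1$.

\subsection{The canonical Higgs field}
A \emph{chart} is a map from an affinoid to the torus $\TT^d=\{|T_1|=\dots=|T_d|=1\}$ that is a composition of rational embeddings and finite \'etale maps. If $X$ has a chart, the $p$-power roots of the $T_i$ define a torsor $X_\infty\to X$ under $\Gamma=\Z_p^d$. Let $(E,\theta)$ be a Higgs bundle, with $\theta=\sum\theta_i\,d\log T_i$. It is \emph{small} if the $\theta_i$ are sufficiently divisible by $p$ on some lattice. In that case we put
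\[
\LS(E,\theta)=X_\infty\times^\Gamma\nu^*E,\qquad\text{where $\gamma\in\Gamma$ acts on $E$ by }\exp\big(\textstyle\sum\gamma_i\theta_i\big).
\]
Replacing $T_i$ by $T_i^{1/p^n}$ multiplies $\theta_i$ by $p^n$, so every Higgs bundle is \'etale locally small. The following combines Faltings' local correspondence with the construction of Rodr\'iguez Camargo \cite{RC22}.

\begin{theorem}[{\cite[\S4]{Heu25}}]\label{local}
Every $v$-vector bundle $V$ on $X$ is \'etale locally of the form $\LS(E,\theta)$. It carries a Higgs field $\theta_V\colon V\to V\otimes\Omega^1_X$, functorial in $V$ and $X$, which on $\LS(E,\theta)$ is induced by $\theta$.
\end{theorem}

This fixes the sign of $\theta_V$. The local description shows that $\theta_V$ is compatible with tensor operations. Vector bundles on $X_v$ and on $X_{\textup{pro\'et}}$ agree by \cite[Th.\,3.5.8]{KL16}.

\subsection{Spectral varieties}
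A Higgs bundle is a coherent sheaf on $T^*X$, and its spectral variety is the reduced support of this sheaf. By Theorem \ref{local}, the joint eigenvalues of $\theta_V$ likewise form a reduced closed subspace $Z(V)\subset T^*X$. In both cases the subspace is finite over $X$, and each of its irreducible components surjects onto $X$. We call any subspace with these properties a spectral variety.

Let $Z_n$ be the thickening of $Z$ defined by the $n$-th power of its ideal. This ideal acts on objects of $\Higgs_Z(X)$ and $\Vect_Z(X_v)$ by commuting nilpotent endomorphisms. Hence an object of rank at most $n$ is a module over $\so_{Z_n}$.

\begin{lemma}\label{forms}
Let $Z$ be a reduced closed subspace of a smooth space $M$, and let $\eta$ be a differential form on $M$. The following are equivalent:
\begin{enumerate}
\item $\eta$ pulls back to zero on the smooth locus of $Z$;
\item $\eta$ pulls back to zero along some proper surjection $Y\to Z$ with $Y$ smooth;
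\item $\eta$ pulls back to zero along every morphism $Y\to Z$ with $Y$ smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
A resolution of $Z$ gives (1)$\Rightarrow$(2), and (3)$\Rightarrow$(1) is clear. Suppose $Y$ is as in (2), and let $Y'\to Z$ be a morphism with $Y'$ smooth. Then $\eta$ vanishes on a resolution of $(Y\times_ZY')_{\rm red}$. This resolution is proper and surjective over $Y'$, so $\eta$ vanishes on $Y'$ by generic smoothness.
\end{proof}

When these conditions hold we say that $\eta$ \emph{vanishes on $Z$}. Thus a spectral variety is Lagrangian if and only if $d\lambda$ vanishes on it.

\subsection{Higgs--Tate torsors}
A \emph{lift} of $X$ is a flat adic space $\mathbb X$ over $B_2$ with reduction $X$. Affinoids and Stein spaces have lifts, because $H^2(X,T_X)=0$. A variety will always be given the lift obtained by base change along $s$. With this convention every morphism of varieties lifts.

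The \emph{Higgs--Tate torsor} $\sT_{\mathbb X}$ of Abbes and Gros is the sheaf on $X_v$ of $B_2$-algebra maps $\sigma\colon\so_{\mathbb X}\to\BB_2$ lifting $\so_X\to\so$. It is a torsor under $\nu^*T_X$ for the action $(\sigma+v)(g)=\sigma(g)+t\,v(g)$, and it is functorial in $\mathbb X$ \cite[Lem.\,2.13]{Heu25}. Given a chart, lift the $T_i$ to $\mathbb X$. The rule $\sigma(T_i)=[T_i^\flat]$ then defines a map
\begin{equation}\label{chart}
X_\infty\to\sT_{\mathbb X},\qquad\text{equivariant for }\gamma\mapsto\textstyle\sum\gamma_i\,T_i\,\partial/\partial T_i.
\end{equation}

Let $f\colon Z\to X$ be any morphism of rigid spaces and let $\tau\in H^0(Z,f^*\Omega^1_X)$. Pushing out $f^*\sT_{\mathbb X}$ along $\tau$ gives an $\so$-torsor $\sT_\tau$ on $Z_v$. Its sections are the maps $F\colon\sT_{\mathbb X}\to\so$ with $F(\sigma+v)=F(\sigma)-\tau(v)$. Adding such maps identifies $\sT_{\tau+\tau'}$ with the sum of $\sT_\tau$ and $\sT_{\tau'}$.

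If $Z$ is smooth and $f$ comes from a morphism of lifts, then $\sT_\tau$ is canonically the torsor attached to the lift of $Z$ and to the $1$-form on $Z$ induced by $\tau$. For a $1$-form $\omega$ on $X$, \eqref{chart} shows that $\HT[\sT_\omega]=\omega$.

\begin{definition}
An \emph{exponential} of $\tau$ is a $U$-torsor $\sL$ on $Z_v$ together with an isomorphism $\log_*\sL\simeq\sT_\tau$.
\end{definition}

This notion depends only on $Z_{\rm red}$. If $\sL$ and $\sL'$ are exponentials of $\tau$ and $\tau'$, then $\sL\otimes\sL'$ is an exponential of $\tau+\tau'$.

\subsection{Twisting}\label{twisting}
Now let $f\colon Z\to X$ be finite, and put $B=f_*\so_Z$ and $\sB=\nu^*B$. A \emph{$Z$-bundle} is a $v$-vector bundle on $X$ whose $\so$-module structure is extended to a $\sB$-module structure. Write $b\mapsto\bar b$ for the map $\sB\to f_*\so_{Z_v}$, and define a sheaf of groups on $X_v$ by
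\[U_Z=\{(b,u)\in\sB\times f_*U:\ \log u=\bar b\}.\]
At a geometric point $y$ of $X$, a $Z$-bundle $W$ decomposes as $W_y=\bigoplus_{z\in Z_y}W_z$, and $b-\bar b(z)$ is nilpotent on $W_z$.

\begin{lemma}\label{calculus}
There is a unique action of $U_Z$ on $W$ in which $(b,u)$ acts on each $W_z$ by $u(z)\exp(b-\bar b(z))$. It is $\sB$-linear and functorial in $W$. If $|\bar b|\le|p|^2$, then $(b,\exp\bar b)$ acts by $\exp(b)$.
\end{lemma}

\begin{proof}
An endomorphism of a $v$-vector bundle is determined by its geometric fibres. So everything follows once we construct the action of a given $(b,u)$, and this is a $v$-local problem.

We may thus work on a strictly totally disconnected $S=\Spa(R,R^+)$, with $b\in B\otimes R$, in an open and closed neighbourhood of a given rank one point $y$. After shrinking $S$, the idempotents of $B\otimes k(y)$ lift to $B\otimes R$. Treating the factors separately, we may assume that $Z_y$ is a single point $z$.

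Choose $u_0\in U(S)$ with $|u(z)/u_0(y)-1|<|p|^2$. By compactness, after shrinking again we have $|u/u_0-1|\le|p|^2$ on all of $Z\times_XS$. Then $u=u_0\exp(\bar b-\log u_0)$, and all eigenvalues of $b-\log u_0$ on $W$ have absolute value at most $|p|^2$. By Cayley--Hamilton, $u_0\exp(b-\log u_0)$ converges to an automorphism of $W$. It has the required fibres.
\end{proof}

Let $\sL$ be an exponential of $\tau\in H^0(X,B\otimes\Omega^1_X)$. Let $\sT^B_\tau$ be the $\sB$-torsor obtained by pushing out $\sT_{\mathbb X}$ along $\tau$, and put
\[\sL_X=\sT^B_\tau\times_{f_*\sT_\tau}f_*\sL.\]
In a chart, write $\tau=\sum\tau_i\,d\log T_i$.

\begin{lemma}\label{localform}
\'Etale locally on $X$, and after replacing a given chart by $(T_i^{1/p^n})$ for $n\gg0$, we have $\sL_X\simeq X_\infty\times^\Gamma U_Z$, where $\Gamma$ maps to $U_Z$ by
\[\gamma\mapsto\big(\textstyle\sum\gamma_i\tau_i,\ \exp(\sum\gamma_i\bar\tau_i)\big).\]
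In particular $\sL_X$ is a $U_Z$-torsor.
\end{lemma}

\begin{proof}
After extracting roots we have $|\bar\tau_i|\le|p|^2$. By \eqref{chart}, the pushout of $X_\infty\times_XZ$ along $\gamma\mapsto\exp(\sum\gamma_i\bar\tau_i)$ is an exponential of $\tau$, and it has the stated property. By \eqref{logseq}, it differs from $\sL$ by a $\mu_{p^\infty}$-torsor on $Z$. This torsor is \'etale. As $f$ is finite, it is trivial \'etale locally on $X$.
\end{proof}

The \emph{twist} of a $Z$-bundle $W$ is the $Z$-bundle $W^{\sL}=\sL_X\times^{U_Z}W$. Twisting is exact. It has the following compatibilities, since in each case the relevant actions agree on geometric fibres.
\begin{itemize}
\item[(T1)] $(W^{\sL})^{\sL'}=W^{\sL\otimes\sL'}$. In particular, twisting by $\sL^{-1}$ is inverse to twisting by $\sL$.
\item[(T2)] If $g\colon Z'\to Z$ is a morphism of finite $X$-spaces and $W$ is a $Z'$-bundle, then $W^{g^*\sL}=W^{\sL}$.
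\item[(T3)] If $W_i$ is a $Z^{(i)}$-bundle for $i=1,2$, then $W_1^{\sL_1}\otimes W_2^{\sL_2}$ is the twist of the $Z^{(1)}\times_XZ^{(2)}$-bundle $W_1\otimes W_2$ by $\mathrm{pr}_1^*\sL_1\otimes\mathrm{pr}_2^*\sL_2$.
\item[(T4)] Twisting commutes with pullback along morphisms of lifts.
\end{itemize}

\begin{proposition}\label{twist}
\leavevmode
\begin{enumerate}
\item Let $E$ be a $B$-module that is locally free over $\so_X$, and let $\theta$ be the Higgs field on $E$ given by $\tau$. Then $(\nu^*E)^{\sL}$ is \'etale locally $\LS(E,\theta)$. Its canonical Higgs field is given by the action of $\tau$.
\item Let $Z\subset T^*X$ be a spectral variety and $\sL$ an exponential of $\lambda|_Z$. Then $(E,\theta)\mapsto(\nu^*E)^{\sL}$ is an exact equivalence $\Higgs_Z(X)\to\Vect_Z(X_v)$ preserving ranks and spectral varieties.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemmas \ref{calculus} and \ref{localform} and Theorem \ref{local}.

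In (2) we regard $E$ as a module over $Z_n$ for large $n$. By (T2) the twist does not depend on $n$, and by (1) it lies in $\Vect_Z(X_v)$ with the same spectral variety. Morphisms in $\Vect_Z(X_v)$ commute with the canonical Higgs fields, so they are morphisms of $Z_n$-bundles. As $\nu^*$ is fully faithful, (T1) shows that our functor is fully faithful.

Let $V\in\Vect_Z(X_v)$, regarded as a $Z_n$-bundle through $\theta_V$. By Theorem \ref{local} and (1), it is \'etale locally isomorphic to some $(\nu^*E)^{\sL}$ as a $Z_n$-bundle. Hence $V^{\sL^{-1}}$ is \'etale locally trivial. It is therefore the pullback of an analytic vector bundle with an action of $\so_{Z_n}$, that is, of an object of $\Higgs_Z(X)$. This gives the inverse functor. Both functors are exact, because exactness of a sequence of vector bundles can be tested on geometric fibres.
\end{proof}

\section{The differential of the Hodge--Tate logarithm}

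In this section we prove Theorem \ref{lagr}(1). We first treat line bundles.

\begin{proposition}\label{closed}
If $L$ is a $v$-line bundle on the analytification of a smooth variety $Y$, then $d\theta_L=0$.
\end{proposition}

The first lemma is a version, for arbitrary line bundles, of the compatibility with Chern classes in \cite[\S4]{EGN24}.

\begin{lemma}\label{bound}
Let $L$ be a $v$-line bundle on $\TT^d$. The coefficients of $d\theta_L$ in the basis $d\log T_i\wedge d\log T_j$ have supremum norm at most $1$.
\end{lemma}

\begin{proof}
The sequence $0\to\Z_p\to\varprojlim_{x\mapsto x^p}\so^\times\to\so^\times\to0$ defines a class $c(L)\in H^2_v(\TT^d,\Z_p)$. Its image $c_{\so}(L)$ in $H^2_v(\TT^d,\so)\simeq\Omega^2(\TT^d)$ comes from $H^2_v(\TT^d,\so^+)$. Up to bounded torsion, the latter group is the free $\so^+(\TT^d)$-module on the products of two Kummer classes $e_i$ of the $T_i$, and the error terms are killed by $\zeta_p-1$ or almost zero \cite[Lem.\,5.5]{Sch13}. So $c_{\so}(L)$ has coefficients of norm at most $1$. It remains to show that
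\begin{equation}\label{curv}
\HT(c_{\so}(L))=\pm\,d\theta_L.
\end{equation}

The Teichm\"uller map sends the sequence above to
\[0\to\so\xrightarrow{a\mapsto1+ta}\BB_2^\times\to\so^\times\to0.\]
So $c_{\so}(L)$ is the boundary of $[L]$ for this extension. Over $1+p^2\so^+$, the exponential identifies this extension with the restriction of \eqref{bock} to $p^2\so^+$. Let $\beta$ be the boundary map of \eqref{bock}.

Equation \eqref{curv} is \'etale local. We may thus assume that $L=\LS(\so,\sum a_i\,d\log T_i)$ with $|a_i|\le|p|^2$. Then $[L]=\exp(\sum a_ie_i)$. As the $e_i$ have coefficients in $\Z_p$, we get
\[c_{\so}(L)=\beta\big(\textstyle\sum a_ie_i\big)=\sum\beta(a_i)\cup e_i.\]
If $\tilde a$ lifts a function $a$ to $\mathbb X$, the map $\sigma\mapsto\sigma(\tilde a)$ identifies $\sT_{da}$ with the torsor of lifts of $a$ to $\BB_2$. Hence $\HT(\beta(a))=\pm da$, with a universal sign, and \eqref{curv} follows.
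\end{proof}

\begin{lemma}\label{liouville}
Let $Y$ be a smooth variety of dimension $d$, and $\overline Y$ a smooth compactification with strict normal crossing boundary $D$. Let $\eta$ be an analytic section of $(\Omega^1_Y)^{\otimes m}$. Suppose that, for all morphisms $\TT^d\to Y^{\an}$, the coefficients of the pullback of $\eta$ in the basis formed from the $d\log T_i$ are bounded by a common constant. Then $\eta$ is an algebraic section of $\Omega^1_{\overline Y}(\log D)^{\otimes m}$.
\end{lemma}

\begin{proof}
By Kiehl \cite[Th.\,1.18]{Kie67}, $\overline Y^{\an}$ is covered by products of a smooth affinoid $N$ and a closed unit polydisc with coordinates $T_1,\dots,T_k$, in which $D=\{T_1\cdots T_k=0\}$. Expand $\eta$ as a Laurent series in $T_1,\dots,T_k$, using the $d\log T_i$ and the forms on $N$.

Take a closed polydisc in $N$, with coordinates $T_{k+1},\dots,T_d$ of radius $1$. Apply the hypothesis to the tori on which $|T_i|=r_i$ for $i\le k$ and $|T_i|=1$ for $i>k$. Letting each $r_i$ tend to $0$, we see that all coefficients with a negative exponent vanish on that polydisc. Such polydiscs exist in every component of $N$, so these coefficients vanish on $N$. Thus $\eta$ extends with logarithmic poles, and it is algebraic by GAGA.
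\end{proof}

\begin{proof}[Proof of Proposition \ref{closed}]
By Lemmas \ref{bound} and \ref{liouville}, $d\theta_L$ lies in $H^0(\overline Y,\Omega^2(\log D))$. This space injects into $H^2_{\dR}(Y)$ by \cite[Cor.\,3.2.13]{Del71}, and $H^2_{\dR}(Y)\simeq H^2_{\dR}(Y^{\an})$ by \cite{Kie67}. The form $d\theta_L$ is exact on $Y^{\an}$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lagr}(1)]
Suppose that $Z(V)$ is \'etale over the dense open $X^0\subset X$. By L\"utkebohmert's Riemann existence theorem \cite[Th.\,3.1]{Lut93}, its restriction to $X^0$ is the analytification of a smooth variety $Y$.

The spectral variety of $V|_Y$ is $Y\times_{X^0}Y$. It contains the diagonal, which is the graph of $\lambda|_Y$, as an open and closed subspace. The corresponding idempotent cuts out a direct summand $V'\subset V|_Y$ of nowhere zero rank $m$, on which $\theta_{V'}-\lambda$ is nilpotent. The line bundle $\det V'$ has Higgs field $m\lambda|_Y$. So $d\lambda|_Y=0$ by Proposition \ref{closed}. Since $Y$ is dense in $Z(V)$, the latter is Lagrangian.
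\end{proof}

\section{The correspondence for algebraic varieties}

In this section all functions, forms and morphisms are algebraic. We construct exponentials of closed forms functorially, and deduce Theorem \ref{main}.

\subsection{Primitives modulo constants}
Put $\bT_\tau=\sT_\tau/\uC$. This is a torsor under $\so/\uC$, and a section of it is the same thing as a $\uC$-subtorsor of $\sT_\tau$.

\begin{proposition}\label{primitive}
To each smooth variety $Y$ and each closed $1$-form $\omega$ on $Y$ one can attach a section $q_\omega\in H^0(Y_v,\bT_\omega)$ so that
\[q_{\omega+\omega'}=q_\omega+q_{\omega'},\qquad g^*q_\omega=q_{g^*\omega}\]
for every morphism $g$ of smooth varieties.
\end{proposition}

\begin{proof}
(i) \emph{Elementary primitives.} Put $\Log(Y)=\so(Y)\oplus(C\otimes_{\Z}\so(Y)^\times)$. We write its elements as $\ell=g+\sum c_i\log x_i$, and set $d\ell=dg+\sum c_i\,d\log x_i$.

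For a function $g$, choose $v$-locally a lift $\hat g\in\BB^{\varphi=p}$. For a unit $x$, choose $v$-locally a system $x^\flat$ of $p$-power roots. The formulas
\[
F_g(\sigma)=\frac{\hat g-\sigma(g)}{t},\qquad F_{\log x}(\sigma)=\frac{[x^\flat]/\sigma(x)-1}{t}
\]
define local sections of $\sT_{dg}$ and $\sT_{d\log x}$. Other choices change them by sections of $\Q_p$ and $\Z_p$ respectively. So $F_g+\sum c_iF_{\log x_i}$ defines a global section
\[\kappa(\ell)\in H^0(Y_v,\bT_{d\ell}).\]
It is additive in $\ell$ and functorial in $Y$.

(ii) \emph{Local form at infinity.} Let $\overline Y$ be a smooth compactification of $Y$ with strict normal crossing boundary $D$. A \emph{presentation} of $\omega$ is a Zariski open cover $(Y_\alpha)$ of $\overline Y$, together with elements $\ell_\alpha\in\Log(Y_\alpha\cap Y)$ such that $\omega_\alpha=\omega-d\ell_\alpha$ is regular on $Y_\alpha$.

Presentations exist. Take local coordinates in which $D=\{T_1\cdots T_k=0\}$, and suppose that $\omega\in T_1^{-m_1}\cdots T_k^{-m_k}\Omega^1(\log D)$ with $m_1>0$. Put $g=\langle\omega,T_1\partial/\partial T_1\rangle$. As $\omega$ is closed, $dg$ is the Lie derivative of $\omega$ along $T_1\partial/\partial T_1$. Therefore replacing $\omega$ by $\omega+dg/m_1$ lowers $m_1$ without raising the other $m_i$. After finitely many steps we reach a closed logarithmic form. Its residues $c_i$ are constant, and subtracting $\sum c_i\,d\log T_i$ makes it regular.

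Next, let $Y'\subset\overline Y$ be open, and let $\ell\in\Log(Y'\cap Y)$ be such that $d\ell$ is regular on $Y'$. We claim that $\ell$ lies in the subgroup $\Log(Y')$. Indeed, the residues of $d\ell$ vanish, so the component of $\ell$ in $C\otimes\so(Y'\cap Y)^\times$ has zero divisor on $Y'$. It therefore lies in $C\otimes\so(Y')^\times$. The remaining component is a function whose differential is regular on $Y'$, so it is regular too.

(iii) \emph{Extension of the torsor.} Fix a presentation. By (ii), $\ell_\alpha-\ell_\beta\in\Log(Y_\alpha\cap Y_\beta)$. Adding $\kappa(\ell_\alpha-\ell_\beta)$ gives an isomorphism $\bT_{\omega_\alpha}\to\bT_{\omega_\beta}$ over all of $Y_\alpha\cap Y_\beta$, including the boundary. These isomorphisms satisfy the cocycle condition, because $\kappa$ is additive. So the $\bT_{\omega_\alpha}$ glue to an $\so/\uC$-torsor $\mathscr P$ on $\overline Y_v$. Adding $\kappa(\ell_\alpha)$ on each $Y_\alpha\cap Y$ identifies $\mathscr P|_Y$ with $\bT_\omega$.

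(iv) \emph{The canonical section.} By Scholze's primitive comparison theorem \cite[Th.\,5.1]{Sch13}, the maps
\[R\Gamma(\overline Y_v,\so_C/p^n)\to R\Gamma(\overline Y_v,\so^+/p^n)\]
are almost isomorphisms, where the coefficients on the left are constant. Taking the derived limit and inverting $p$ gives $R\Gamma(\overline Y_v,\uC)\simeq R\Gamma(\overline Y_v,\so)$. Hence
\[R\Gamma(\overline Y_v,\so/\uC)=0,\]
and $\mathscr P$ has exactly one global section. We define $q_\omega$ as its restriction to $Y$.

(v) \emph{Compatibilities.} The union of two presentations on $\overline Y$ is a presentation. So $q_\omega$ does not depend on the presentation.

Let $g\colon Y'\to Y$ extend to $\bar g\colon\overline Y'\to\overline Y$. Pulling back a presentation of $\omega$ gives a presentation of $g^*\omega$, whose glued torsor is $\bar g^*\mathscr P$. By uniqueness of the section, $g^*q_\omega=q_{g^*\omega}$. Any two compactifications are dominated by a third, so the case $g=\mathrm{id}$ shows that $q_\omega$ does not depend on $\overline Y$. Every $g$ extends to suitable compactifications, which proves functoriality. Finally, adding presentations on a common cover proves additivity.
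\end{proof}

\subsection{Singular varieties}
Let $X$ be a smooth variety, $f\colon Z\to X$ a morphism from an arbitrary variety, and $\tau\in H^0(Z,f^*\Omega^1_X)$. We say that $\tau$ is \emph{closed} if, for every morphism $Y\to Z$ with $Y$ smooth, the induced $1$-form $\tau_Y$ is closed. Recall that $\sT_\tau|_Y=\sT_{\tau_Y}$ canonically.

\begin{lemma}\label{descent}
If $\tau$ is closed, there is a unique $q_\tau\in H^0(Z_v,\bT_\tau)$ that pulls back to $q_{\tau_Y}$ for every smooth variety $Y$ over $Z$. It is additive in $\tau$ and functorial in the pair $(Z,X)$.
\end{lemma}

\begin{proof}
Choose proper surjections $Y_0\to Z$ and $Y_1\to Y_0\times_ZY_0$ with $Y_0$ and $Y_1$ smooth. Both pullbacks of $q_{\tau_{Y_0}}$ to $Y_1$ equal $q_{\tau_{Y_1}}$. As both surjections are $v$-covers, $q_{\tau_{Y_0}}$ descends to a section $q_\tau$ on $Z$. Given another smooth $Y\to Z$, the sections $q_\tau|_Y$ and $q_{\tau_Y}$ agree on a resolution of $(Y\times_ZY_0)_{\rm red}$, hence on $Y$. This property determines $q_\tau$, and so implies the last assertion.
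\end{proof}

Let $Q_\tau\subset\sT_\tau$ be the $\uC$-subtorsor defined by $q_\tau$. Since $\log\circ\Exp=\mathrm{id}$, the pushout
\begin{equation}\label{canexp}
\sL_\tau=Q_\tau\times^{\uC,\Exp}U
\end{equation}
is an exponential of $\tau$. It is functorial in $(Z,X)$. The equality of subtorsors $Q_\tau+Q_{\tau'}=Q_{\tau+\tau'}$ gives isomorphisms $\sL_\tau\otimes\sL_{\tau'}\simeq\sL_{\tau+\tau'}$, which are functorial, associative, commutative and unital.

\subsection{Proof of Theorem \ref{main}}
Let $Z\subset T^*X$ be an algebraic Lagrangian spectral variety. By Lemma \ref{forms}, $\lambda$ is closed on $Z$ and on its thickenings. So \eqref{canexp} and Proposition \ref{twist} give an exact equivalence
\[\Higgs_Z(X)\to\Vect_Z(X_v),\qquad(E,\theta)\mapsto(\nu^*E)^{\sL_\lambda}.\]
By (T2) and the functoriality of $\sL_\lambda$, these equivalences are compatible with enlarging $Z$. A finite union of algebraic Lagrangian spectral varieties is again one. Passing to the union over $Z$, we get an exact equivalence $\mathrm S_X$ onto the $v$-vector bundles with algebraic Lagrangian spectral variety. An algebraic spectral variety is \'etale over a dense open subset of $X$. So Theorem \ref{lagr}(1) shows that this is the category on the right side of Theorem \ref{main}.

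Let $E_1,E_2$ be objects of the left side, with spectral varieties $Z^{(1)},Z^{(2)}$. The spectral variety $Z^{(3)}$ of $E_1\otimes E_2$ is the image of the addition map $Z^{(1)}\times_XZ^{(2)}\to T^*X$. It is algebraic. The addition map pulls $\lambda$ back to $\mathrm{pr}_1^*\lambda+\mathrm{pr}_2^*\lambda$, which is closed, so $Z^{(3)}$ is Lagrangian by Lemma \ref{forms}.

For each $n$, addition maps $Z^{(1)}_n\times_XZ^{(2)}_n$ into a thickening of $Z^{(3)}$, and it pulls $\sL_\lambda$ back to $\mathrm{pr}_1^*\sL_\lambda\otimes\mathrm{pr}_2^*\sL_\lambda$. Now (T2) and (T3) give
\[\mathrm S_X(E_1\otimes E_2)\simeq\mathrm S_X(E_1)\otimes\mathrm S_X(E_2).\]
These isomorphisms respect the associativity, commutativity and unit constraints, because the isomorphisms $\sL_\tau\otimes\sL_{\tau'}\simeq\sL_{\tau+\tau'}$ do.

Finally, let $h\colon X'\to X$ be a morphism of smooth varieties and let $E$ have spectral variety $Z$. The spectral variety of $h^*E$ is the image of $Z\times_XX'$ in $T^*X'$. It is algebraic, and it is Lagrangian by Lemma \ref{forms}. By Lemma \ref{descent}, the two pullbacks of the exponentials $\sL_\lambda$ to $Z\times_XX'$ agree. So (T2) and (T4) give $h^*\mathrm S_X\simeq\mathrm S_{X'}h^*$, compatibly with composition and tensor products.\qed

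\section{The correspondence for Stein spaces}

For a $1$-form $\eta$ on a smooth Stein space $M$, write $[\eta]=\HT^{-1}(\eta)\in H^1_v(M,\so)$. This is the class of $\sT_\eta$ for any lift of $M$. Theorem \ref{known}(2) says that $[\eta]$ lifts to $H^1_v(M,U)$ when $d\eta=0$. We extend this to singular subspaces.

\begin{theorem}\label{singular}
Let $M$ be a smooth connected Stein space, $Z\subsetneq M$ a reduced closed subspace, and $\lambda$ a $1$-form on $M$ such that $d\lambda$ vanishes on $Z$. Then $[\lambda]|_Z$ lies in the image of $\log\colon H^1_v(Z,U)\to H^1_v(Z,\so)$.
\end{theorem}

Theorem \ref{stein} follows at once. Choose a lift $\mathbb X$ of $X$ and take $M=T^*X$, which is Stein. Its lift $T^*\mathbb X$ maps to $\mathbb X$, so the torsor $\sT_\lambda$ on $Z$ has class $[\lambda]|_Z$. Hence $\lambda|_Z$ has an exponential, and Proposition \ref{twist}(2) applies.

The proof of Theorem \ref{singular} rests on two statements, proved in the following subsections.

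\begin{proposition}\label{vanish}
Let $Z$ be a reduced closed subspace of a smooth Stein space $M$. If a $1$-form $\eta$ on $M$ vanishes on $Z$, then $[\eta]|_Z=0$ in $H^1_v(Z,\so)$.
\end{proposition}

\begin{proposition}\label{extend}
In the situation of Theorem \ref{singular}, there are a Stein open neighbourhood $N$ of $Z$, a closed $1$-form $\omega$ on $N$, and a reduced closed subspace $Z'\subset N\times\A^1$ such that:
\begin{enumerate}
\item the projection induces a finite bijective map $Z'\to Z$;
\item $\lambda-\omega+dT$ vanishes on $Z'$, where $T$ is the coordinate of $\A^1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{singular}]
The map $Z'\to Z$ is a universal homeomorphism, so it is an isomorphism of diamonds \cite[Prop.\,10.2.1]{SW20}. Proposition \ref{vanish}, applied on $N\times\A^1$, gives $[\lambda]|_{Z'}=[\omega-dT]|_{Z'}$. The form $\omega-dT$ is closed on the smooth Stein space $N\times\A^1$. By Theorem \ref{known}(2), its class lifts to $H^1_v(N\times\A^1,U)$. Restrict this lift to $Z'$.
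\end{proof}

\subsection{Forms that vanish on a subspace}
The idea is to lift a resolution of $Z$ to $B_2$. The section $s$ is not continuous, so it does not act on affinoid algebras. It does act on their completed local rings, and this is enough.

\begin{lemma}\label{lifting}
Let $A$ be a smooth affinoid algebra with a lift $\tilde A$. Every diagram $R_0\rightrightarrows R_1$ of $A$-algebras of finite type is the reduction of a diagram $\tilde R_0\rightrightarrows\tilde R_1$ of $\tilde A$-algebras of finite type that are flat over $B_2$.
\end{lemma}

\begin{proof}
We first show that every finitely generated subring $A_0=\Q[a_1,\dots,a_m]\subset A$ admits a ring homomorphism $s_0\colon A_0\to\tilde A$ lifting the inclusion. Let $P_1,\dots,P_k$ generate the ideal of relations among the $a_i$ over $\Q$. Choose lifts $\tilde a_i$, and write $P_j(\tilde a)=tb_j$ with $b_j\in A$. The elements $\tilde a_i+tx_i$ define $s_0$ if and only if
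\[b_j+\textstyle\sum_i(\partial_iP_j)(a)\,x_i=0\qquad(1\le j\le k).\]
This is a finite system of linear equations over $A$. At each maximal ideal, the completion of $\tilde A\to A$ has the form $B_2[[T_1,\dots,T_n]]\to C[[T_1,\dots,T_n]]$. Applying $s$ to coefficients gives a ring-theoretic section of this map. So the system is solvable in every completed local ring of $A$. By faithful flatness it is solvable in $A$.

Now choose presentations $R_i=A[X^{(i)}]/(f^{(i)}_j)$. Take $A_0$ large enough to contain the coefficients of the following finite list of polynomials:
\begin{itemize}
\item the $f^{(i)}_j$, and the entries of a set of generators of their module of syzygies;
\item polynomials defining the two maps $R_0\to R_1$;
\item polynomials expressing the images of the $f^{(0)}_j$ in terms of the $f^{(1)}_j$.
\end{itemize}
Applying $s_0$ to all coefficients gives a diagram $\tilde R_0\rightrightarrows\tilde R_1$. Every syzygy among the $f^{(i)}_j$ lifts, so $\tilde R_i$ is flat over $B_2$.
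\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
The direct image of $\so$ from $Z_v$ to the analytic site of $Z$ is the structure sheaf of the seminormalization \cite[Th.\,8.2.3]{KL16}. It is coherent, and $Z$ is Stein. It is therefore enough to show that $\sT_\eta|_Z$ is trivial locally on $Z$. So we may replace $M$ by an affinoid $\Spa A$ with lift $\tilde A$, and $Z$ by $\Spa A/I$.

Let $Y_0=\Spec R_0$ be the disjoint union of the members of a finite affine open cover of a resolution of $\Spec A/I$. Construct $Y_1=\Spec R_1$ in the same way from the reduced scheme underlying $Y_0\times_{\Spec A/I}Y_0$. The analytifications of $Y_0$ and $Y_1$ are smooth, and the maps $Y_0\to Z$ and $Y_1\to Y_0\times_ZY_0$ are $v$-covers.

Lift $R_0\rightrightarrows R_1$ by Lemma \ref{lifting}, and analytify. The analytifications are still flat over $B_2$: analytification over $A$ is flat, so the analytic syzygies are generated by the algebraic ones, and these lift. We thus obtain lifts of $Y_0$ and $Y_1$, compatible with the two projections and with the maps to the lift of $M$.

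By Lemma \ref{forms}, $\eta$ pulls back to zero on $Y_0$ and $Y_1$. Functoriality of Higgs--Tate torsors now identifies $\sT_\eta|_{Y_i}$ with the torsor of the zero form on $Y_i$, which is canonically trivial. The two pullbacks to $Y_1$ of the trivialization on $Y_0$ both equal the trivialization on $Y_1$. So it descends to $Z$.
\end{proof}

\subsection{Closed forms on a neighbourhood}
Here we work with Berkovich spaces. All spaces that occur are paracompact and without boundary.

\begin{lemma}\label{nbhd}
In the situation of Theorem \ref{singular}, $Z$ has a basis of Stein open neighbourhoods in $M$.
\end{lemma}

\begin{proof}
Embed $M$ as a closed subspace of an affine space \cite{Lut73}, with coordinates $T_i$. By induction on the dimension, $Z$ is the common zero set of finitely many global functions $g_j$. Put $|T|=\max|T_i|$ and $|g|=\max|g_j|$.

Let $N_0$ be an open neighbourhood of $Z$. On each compact set $\{|T|\le r\}\setminus N_0$, the function $|g|$ has a positive lower bound. An entire series $\sum c_mT^m$ in one variable can be chosen with $\max_m|c_m|r^m$ growing faster than any given function of $r$. So for a suitable entire series,
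\[N=\{x\in M:\ |c_m|\,|T(x)|^m\,|g(x)|<1\text{ for all }m\ge0\}\]
satisfies $Z\subset N\subset N_0$. This set is the union, for $n\ge1$, of the domains
\[\{\,|T_i|\le|p|^{-n},\ \ |c_mT_i^mg_j|\le|p|^{1/n}\ \text{ for all }i,j,m\,\}.\]
Each is defined by finitely many of these inequalities, and is a relatively compact Weierstrass domain in the next.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extend}]
Let $\pi\colon M'\to M$ be a principalization of the ideal of $Z$ \cite{Tem18}. Locally on $M$, it is a finite composition of blow-ups in smooth centres, and $D=\pi^{-1}(Z)_{\rm red}$ is a strict normal crossing divisor. In particular $\pi$ is proper with connected fibres, $R\pi_*\so_{M'}=\so_M$, and $\pi_*\Omega^1_{M'}=\Omega^1_M$.

For a sheaf on $M'$, we denote by $|_D$ its topological inverse image on $D$. Let $\sK^i\subset\Omega^i_{M'}|_D$ be the sheaf of germs of forms that pull back to zero on every local component of $D$. By Lemma \ref{forms}, $\pi^*d\lambda$ is a closed section of $\sK^2$.

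(i) \emph{The complex $0\to\sK^0\to\sK^1\to\cdots$ is exact.} Near $x\in D$, choose \'etale coordinates with $D=\{T_1\cdots T_k=0\}$ and $x\in D_1=\{T_1=0\}$. The germs of $M'$ at $x$ and of $D_1\times\A^1$ at $(x,0)$ are \'etale over the same germ of affine space, and have the same completed residue field. So they are isomorphic, compatibly with the coordinates \cite[Th.\,3.4.1]{Ber93}.

Define $H(\alpha)=\int_0^{T_1}\iota_{\partial/\partial T_1}\alpha\;dT_1$ by termwise integration. It converges after shrinking the radius in $T_1$. It commutes with restriction to $\{T_j=0\}$ for $j\ne1$, and its values vanish on $D_1$. So it preserves $\sK^\bullet$. On forms that pull back to zero on $D_1$ we have $dH+Hd=\mathrm{id}$, which proves the claim.

(ii) \emph{Gluing.} By (i), on an open cover of $D$ we can write
\[\pi^*d\lambda=d\eta_\alpha,\qquad\eta_\alpha-\eta_\beta=dg_{\alpha\beta},\]
with $\eta_\alpha\in\sK^1$ and unique $g_{\alpha\beta}\in\sK^0$. By uniqueness, $(g_{\alpha\beta})$ is a cocycle.

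Since $\pi$ is proper, Lemma \ref{nbhd} shows that the sets $\pi^{-1}(N)$, for $N$ a Stein neighbourhood of $Z$, form a basis of neighbourhoods of $D$. By paracompactness,
\[H^1(D,\so_{M'}|_D)=\varinjlim_NH^1(\pi^{-1}(N),\so_{M'})=\varinjlim_NH^1(N,\so_N)=0.\]
So $g_{\alpha\beta}=h_\alpha-h_\beta$ for sections $h_\alpha$ of $\so_{M'}|_D$. As the $g_{\alpha\beta}$ vanish on $D$, the $h_\alpha$ glue to an analytic function $h$ on $D$.

The forms $\pi^*\lambda-\eta_\alpha+dh_\alpha$ are closed and agree on overlaps. They define a closed form on $\pi^{-1}(N)$ for some Stein $N$. This form is $\pi^*\omega$ for a closed form $\omega$ on $N$. By construction, $\pi^*(\lambda-\omega)+dh$ is zero on the normalization of $D$.

(iii) \emph{The graph.} Let $Z'$ be the image of the proper map $(\pi,h)\colon D\to N\times\A^1$. It is a closed analytic subspace. The fibres of $D\to Z$ are proper and connected, so $h$ is constant on them. Hence $Z'\to Z$ is proper and bijective, and therefore finite. The normalization of $D$ is smooth, and proper and surjective over $Z'$. By (ii) and Lemma \ref{forms}, $\lambda-\omega+dT$ vanishes on $Z'$.
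\end{proof}

\section{Examples}

\subsection{Logarithmic and irregular singularities}
Let $X$ be a smooth connected variety. If $\ell\in\Log(X)$, then $q_{d\ell}=\kappa(\ell)$, as one sees from the presentation with all $\ell_\alpha=\ell$. This makes two cases of Theorem \ref{main} explicit.

For a unit $x$ and $c\in C$, the bundle $\mathrm S_X(\so,c\,d\log x)$ is induced from the Kummer $\Z_p$-torsor of $x$ by the character $a\mapsto\Exp(ca)$. For a function $g$, the bundle $\mathrm S_X(\so,dg)$ is induced by $\Exp$ from the $\Q_p$-torsor obtained by pulling back \eqref{fund} along $g$. The second bundle plays the role of the irregular connection $d+dg$.

\subsection{Representations of the fundamental group}

\begin{proposition}\label{reps}
Let $X$ be a smooth connected variety and $\rho\colon\pi_1^{\eet}(X)\to{\rm GL}_r(C)$ a continuous representation. The associated $v$-vector bundle $V_\rho$ has algebraic spectral variety. Hence $\mathrm S_X^{-1}$ gives an exact tensor functor from such representations to Higgs bundles on $X^{\an}$ with algebraic Lagrangian spectral variety.
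\end{proposition}

\begin{proof}
The assertion can be checked on a finite \'etale cover of $X$. So we may assume that $\rho$ takes values in $1+p^nM_r(\so_C)$, with $n$ as large as we like. For a suitable fixed $n$, the pullback of $V_\rho$ along any map $\TT^d\to X^{\an}$ is small in the sense of Faltings. By his local correspondence \cite{Fal05}, it is $\LS(E,\theta)$ with the $\theta_i$ preserving a lattice.

The coefficients of the characteristic polynomial of $\theta_{V_\rho}$ are symmetric differentials, and we have just shown that they satisfy the hypothesis of Lemma \ref{liouville}. So they are algebraic. The spectral variety is the set of covectors $\xi$ such that $\xi(v)$ is an eigenvalue of $\theta_{V_\rho}(v)$ for all tangent vectors $v$. It is therefore algebraic too.
\end{proof}

\subsection{The affine plane}
We now prove Theorem \ref{lagr}(2). We construct a non-Lagrangian bundle on the open subspace
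\[M=\{(x,y)\in\A^2:\ |y|\le\max(1,|x|)\},\]
and then map the whole plane into $M$.

\begin{lemma}\label{onM}
Let $f\colon Z\to\A^2$ be the double cover $w^2=1+x^6$, and put
\[\tau=w\,(4y\,dx+x\,dy)\in H^0(Z,f^*\Omega^1_{\A^2}).\]
For $n\gg0$, the restriction of $p^n\tau$ to $f^{-1}(M)$ has an exponential.
\end{lemma}

\begin{proof}
The surface $Z$ is smooth. Using $w\,dw=3x^5dx$, we find the following equality of $1$-forms on $Z$:
\begin{equation}\label{tau}
\tau=d(xyw)+3y\,\frac{dx}{w}.
\end{equation}
The form $p^nd(xyw)$ has an exponential by \eqref{canexp}. It remains to treat the second term.

Let $\Sigma$ be the smooth projective curve of genus $2$ with affine equation $w^2=1+x^6$. The form $dx/w$ generates $\Omega^1_\Sigma$ on the affine part, and $x\,dx/w$ generates it on $\{|x|\ge1\}$, including the two points at infinity. So $Z$ is an open subvariety of $T^*\Sigma$, with tautological form $y\,dx/w$, and $\sT_{3y\,dx/w}$ extends to $T^*\Sigma$.

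On $f^{-1}(M)$ we have $|y|\le1$ where $|x|\le1$, and $|y/x|\le1$ where $|x|\ge1$. Hence $f^{-1}(M)$ lies in a quasi-compact open subspace $N\subset T^*\Sigma$. On $N$ we have $H^1_v(N,\so)=H^1_v(N,\so^+)[1/p]$. So for $n\gg0$, the class $p^n[\sT_{3y\,dx/w}]$ comes from $H^1_v(N,p^2\so^+)$. It then lifts to $H^1_v(N,U)$ by the usual exponential.
\end{proof}

\begin{lemma}\label{FB}
There is an \'etale morphism of rigid spaces $\Phi\colon\A^2\to M$.
\end{lemma}

\begin{proof}
Consider the automorphisms $A(x,y)=p^{-1}(y,x)$ and $H(x,y)=(x,y+p^{-2}x^2)$, and the H\'enon map
\[G=A\circ H\colon(x,y)\mapsto(x',y')=(p^{-1}y+p^{-3}x^2,\ p^{-1}x).\]
We claim that $G(M)\subset M$. Let $(x,y)\in M$. If $|x|\le|p|$, then $|y'|\le1$. If $|x|>|p|$, then $|p^{-2}x^2|>\max(1,|x|)\ge|y|$, and so $|x'|=|p^{-3}x^2|>|y'|$. In both cases $(x',y')\in M$.

Put $\Phi_n=G^nA^{-n}=H_1\circ\cdots\circ H_n$, where $H_n=A^nHA^{-n}$. Explicitly,
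\[
H_n(x,y)=\begin{cases}(x,\ y+p^{n-2}x^2)&\text{for $n$ even,}\\(x+p^{n-2}y^2,\ y)&\text{for $n$ odd.}\end{cases}
\]
Let $\Delta$ be a closed polydisc $\{|x|,|y|\le r\}$. For large $n$, the map $H_n$ preserves $\Delta$, and it tends to the identity on $\Delta$ as $n\to\infty$. So the $\Phi_n$ converge on every $\Delta$ to a morphism $\Phi\colon\A^2\to\A^2$. Moreover $\Phi(\Delta)\subset\Phi_n(\Delta)$ for large $n$.

For large $n$ we also have $A^{-n}\Delta\subset M$, whence $\Phi_n(\Delta)\subset G^n(M)\subset M$. Thus $\Phi$ maps into $M$. Each $\Phi_n$ has Jacobian $1$, so $\Phi$ does too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lagr}(2)]
Let $\sL$ be the exponential of $p^n\tau$ given by Lemma \ref{onM}. Twisting $\nu^*f_*\so_Z$ by $\sL$ gives a $v$-vector bundle $V$ of rank $2$ on $M$. By Proposition \ref{twist}(1), the eigenvalues of $\theta_V$ are the two values of $p^n\tau$. By \eqref{tau},
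\[d\tau=-3\,\frac{dx\wedge dy}{w}\ne0.\]

Let $X$ be a smooth connected Stein space of dimension at least $2$. Choose global functions $g_1,g_2$ with $dg_1\wedge dg_2\ne0$; for $X=\A^2$ take the coordinates. Put $h=\Phi\circ(g_1,g_2)\colon X\to M$. There is a nonempty open subspace of $X$ on which $h$ is smooth and avoids the branch locus of $f$. Let $Y$ be the pullback of $Z$ to this subspace.

The space $Y$ is smooth, and it maps to the spectral variety of $h^*V$. Under this map $d\lambda$ pulls back to $p^nh^*d\tau$, which is nonzero. By Lemma \ref{forms}, the spectral variety of $h^*V$ is not Lagrangian.
\end{proof}

\end{document}
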